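\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title{The metric cotype dichotomy and coarse universality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct one sequence of bounded degree expanders whose distortion can be computed in every host that contains large equilateral sets. The $n$-vertex member has distortion $(\log n)^{1-\theta+o(1)}$, where $\theta$ is the best compression exponent with which the host contains all finite metric spaces. Hence Bourgain's embedding theorem is optimal, up to a factor $(\log n)^{o(1)}$, for every host that is not coarsely universal, and for every Banach space of cotype $2$. For cotype $q$ we obtain the exponent $2/q$, which is best possible for expanders. We also prove the full Maurey--Pisier theorem for metric cotype: a metric space of infimal metric cotype $q>2$ contains all the grids $[m]_q^n$ almost isometrically.
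\end{abstract}
\maketitle

\section{Introduction}

Bourgain \cite{B85} proved that every $n$-point metric space embeds into Hilbert space with distortion $O(\log n)$. By Dvoretzky's theorem the same bound holds in every infinite dimensional Banach space. It is a basic question whether a different host can do better without simply containing all finite metric spaces.

For a family $\F$ of metric spaces and a finite metric space $M$, let $c_\F(M)$ be the infimum of the distortions of embeddings of $M$ into members of $\F$. Put $\D_n(\F)=\sup\{c_\F(M):|M|\le n\}$. We identify a single space with the family that consists of it, and call $\F$ \emph{universal} if $c_\F(M)=1$ for all $M$. Mendel and Naor \cite[Theorem 1.6]{MN} showed that a non-universal family satisfies $\D_n(\F)=\Omega((\log n)^\alpha)$ for some $\alpha=\alpha(\F)>0$. The \emph{metric cotype dichotomy problem} asks whether one can always take $\alpha=1$; see \cite{Me} and \cite[Question 10]{Na}.

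The answer is positive for $L_p$ \cite{LLR,Ma97}, for Banach spaces with an unconditional basis and finite cotype \cite{Oz}, and for Banach spaces of nontrivial type \cite{La}. In each case suitable expanders satisfy a Poincar\'e inequality in the host. That method cannot work in general: Cheng and Liu \cite{CL} recently found Banach spaces of finite cotype that contain a snowflake of every separable metric space.

The general bounds come instead from metric cotype. For a metric space $\M$, let $\Gamma_q(\M)$ be the infimum of those $\Gamma$ such that for each $n$ there is an even $m$ for which all $f:\Z_m^n\to\M$ satisfy
\begin{equation}\label{eq:cotype}
\sum_{j=1}^n\E_x\, d\Bigl(f\Bigl(x+\frac m2e_j\Bigr),f(x)\Bigr)^q\le \Gamma^qm^q\,\E_{x,\e}\,d(f(x+\e),f(x))^q .
\end{equation}
Here $x\in\Z_m^n$ and $\e\in\{-1,0,1\}^n$ are uniform. For a Banach space of cotype $q$, the results of \cite{MN} give $\D_n=\Omega((\log n/\log\log n)^{1/q})$. This exponent never exceeds $1/2$, because the torus $\Z_m^n$ is very large compared with the distortion that it certifies.

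We show that the same obstructions already occur in much smaller spaces, and that no inequality needs to be assumed of the host. The \emph{aspect ratio} of a finite metric space is its diameter divided by its least positive distance.

\begin{definition}
Let $\A_\Phi(\F)$ be the supremum of $c_\F(M)$ over all finite metric spaces $M$ of aspect ratio at most $\Phi$, with no restriction on $|M|$. Call $\F$ \emph{wide} if $\A_1(\F)<\infty$. The \emph{distortion exponent} of a wide family is
$$
\beta(\F)=\limsup_{\Phi\to\infty}\frac{\log \A_\Phi(\F)}{\log\Phi}\in[0,1].
$$
\end{definition}

Wideness means that $\F$ contains arbitrarily large equilateral sets with bounded distortion. Every infinite dimensional Banach space is wide. A space with $n$ points and aspect ratio $O(\log n)$, such as an expander, has distortion at most $(\log n)^{\beta(\F)+o(1)}$ by definition. Our main theorem says that one sequence of expanders attains this bound for all hosts at once.

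\begin{theorem}\label{thm:main}
There is a sequence $\{H_J\}$ of bounded degree expander graphs, with $\log|H_J|\asymp J^22^J$, such that every wide family $\F$ satisfies
$$
c_\F(H_J)=(\log|H_J|)^{\beta(\F)+o(1)}\qquad(J\to\infty).
$$
In particular $\D_n(\F)\ge(\log n)^{\beta(\F)-o(1)}$. If $\F$ is not wide, both lower bounds hold with $1$ in place of $\beta(\F)$.
\end{theorem}

The proof has three steps. On an abelian expander, a Lipschitz map into any host is governed by a translation invariant metric, up to small additive errors. Ramsey's theorem shows that such metrics satisfy an inequality of cotype type, with a constant read off from $\A_m(\F)$. This inequality can be iterated on tensors using very few diagonals, and a random quotient then makes the group small.

\subsection{Some applications}

\subsubsection*{1) \textsl{Hosts that are not coarsely universal}}
The number $1-\beta(\F)$ is the best compression exponent with which $\F$ contains all finite metric spaces.

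\begin{theorem}\label{thm:compression}
Let $\F$ be wide and $0\le\theta<1-\beta(\F)$. Every finite metric space $M$ whose positive distances are at least $1$ admits a map $f$ into a rescaled member $Y$ of $\F$ with
\begin{equation}\label{eq:compression}
d_M(x,y)^\theta\le d_Y(f(x),f(y))\le16\,d_M(x,y)\qquad(x\neq y).
\end{equation}
Conversely, if such maps exist for all $M$, with any constant in place of $16$, then $\beta(\F)\le1-\theta$.
\end{theorem}

Call $\F$ \emph{coarsely universal} if such maps exist for all $M$ with $t^\theta$ replaced by some fixed function that tends to infinity.

\begin{corollary}\label{cor:coarse}
If $\F$ is not coarsely universal, then $\D_n(\F)\ge(\log n)^{1-o(1)}$. If $X$ is an infinite dimensional Banach space into which some locally finite metric space does not embed coarsely, then $\D_n(X)=(\log n)^{1-o(1)}$.
\end{corollary}

For these hosts the dichotomy problem thus has a positive answer at the level of the exponent. We do not settle the problem for hosts with $\beta(\F)<1$, and we do not remove the $o(1)$; see Section~\ref{sec:open}.

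\subsubsection*{2) \textsl{Banach spaces of finite cotype}}
Write $C_q(X)$ for the Rademacher cotype $q$ constant of $X$, and $q_X=\inf\{q:C_q(X)<\infty\}$.

\begin{theorem}\label{thm:banach}
Every infinite dimensional Banach space satisfies $\beta(X)\ge2/q_X$. Hence
$$
\D_n(X)\ge(\log n)^{2/q_X-o(1)},
$$
and $\D_n(X)=(\log n)^{1-o(1)}$ if $X$ has cotype $2$. For every $q\in(2,\infty)$ there is a Banach space with $q_X=q$ and $\beta(X)=2/q$.
\end{theorem}

\subsubsection*{3) \textsl{A test for universality}}
The same graphs witness the dichotomy of \cite{MN} for every host.

\begin{corollary}\label{cor:test}
If $c_\F(H_J)\le(\log|H_J|)^{o(1)}$ along a subsequence, then $\F$ is universal.
\end{corollary}

\subsubsection*{4) \textsl{The full Maurey--Pisier theorem for metric cotype}}
Maurey and Pisier \cite{MP} proved that an infinite dimensional Banach space $X$ contains $\ell_{q_X}^n$ almost isometrically for every $n$. Mendel and Naor obtained a metric version for infinite cotype \cite[Theorem 1.5]{MN} and left the case of finite cotype open. We resolve it by an argument that is independent of Theorem~\ref{thm:main}.

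A normed space is \emph{finitely representable} in $\M$ if each of its finite subsets embeds into $\M$ with distortion arbitrarily close to $1$. Let $C_q^*(\M)$ be the supremum of $C_q(E)$ over all such finite dimensional spaces $E$, where $C_q(\{0\})=0$. Put $q_\M=\inf\{q>1:\Gamma_q(\M)<\infty\}$, and let $[m]_q^n$ be the set $\{0,\dots,m\}^n$ with the $\ell_q$ metric.

\begin{theorem}\label{thm:MP}
For every metric space $\M$ and $1<q<\infty$,
$$
\tfrac14C_q^*(\M)\le\Gamma_q(\M)\le C_q^*(\M).
$$
If $2<q_\M\le\infty$, then for all $m,n$ the grid $[m]_{q_\M}^n$ embeds into $\M$ with distortion arbitrarily close to $1$.
\end{theorem}

The real line shows that the last assertion fails when $q_\M=2$.

\section{Preliminaries and notation}

Rescaling a host does not change distortions, so we assume that $\F$ is closed under rescaling. We write $\A_\Phi=\A_\Phi(\F)$ and $\beta=\beta(\F)$. Banach spaces are real, and $C$ denotes universal constants. Unless stated otherwise, $\e$ is uniform on $\{-1,0,1\}^N$.

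If $\F$ is not wide, adjoin to it an infinite equilateral space. This can only decrease distortions. The new family is wide and has exponent $1$, since a large enough equilateral set, together with one point at distance $\Phi$ from it, requires distortion $\Phi$. So the last sentence of Theorem~\ref{thm:main} follows from the rest. From now on $\F$ is wide.

\begin{lemma}\label{lem:mono}
If $1\le t\le m$, then $\A_t\le\A_m\le(m/t)\A_t$.
\end{lemma}

\begin{proof}
The first inequality is clear. Suppose that the positive distances of $(M,d)$ lie in $[1,m]$. Replacing each of them by $\max\{d,m/t\}$ gives a metric of aspect ratio at most $t$, which is within distortion $m/t$ of $d$.
\end{proof}

\begin{definition}
An \emph{$\F$-length} on an abelian group $V$ is a function $\omega:V\to[0,\infty)$ with the following properties.
\begin{enumerate}
\item $\omega(0)=0$, $\omega(-v)=\omega(v)$ and $\omega(v+w)\le\omega(v)+\omega(w)$.
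\item For every finite $A\subseteq V$ there are $Y\in\F$ and $g:A\to Y$ such that
$$
|d_Y(g(a),g(b))-\omega(a-b)|\le2|A|\qquad(a,b\in A).
$$
\end{enumerate}
\end{definition}

The composition of an $\F$-length with a group homomorphism is again an $\F$-length.

\section{Warmup: iterating an inequality on tensors}

For a length on $\Z^N$, the analogue of \eqref{eq:cotype} is
\begin{equation}\label{eq:length}
\Bigl(\frac1N\sum_{j=1}^N\omega(me_j)^p\Bigr)^{1/p}\le\kappa\,\bigl(\E_\e\,\omega(\e)^p\bigr)^{1/p}+B .
\end{equation}
The triangle inequality gives this with $\kappa$ of order $m$, so the gain is $m/\kappa$. Gains multiply under iteration, as in \cite[Lemma 6.2]{MN}. What matters here is that the iteration needs only the diagonals in
$$
\Sigma(N,J)=\bigl\{\e^1\otimes\cdots\otimes\e^J:\ \e^1,\dots,\e^J\in\{-1,0,1\}^N\bigr\}\subseteq(\Z^N)^{\otimes J}.
$$
There are at most $3^{NJ}$ of these, although the dimension is $N^J$. A \emph{basis tensor} is one of the form $e_{j_1}\otimes\cdots\otimes e_{j_J}$.

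\begin{lemma}\label{lem:tensor}
Let $p\ge1$ and $\kappa\ge2$, and suppose that every $\F$-length on $\Z^N$ satisfies \eqref{eq:length}. Let $\omega$ be an $\F$-length on $(\Z^N)^{\otimes J}$ with $\omega\le1$ on $\Sigma(N,J)$. Then for each $k\le J$ there is a basis tensor $e$ with $\omega(m^ke)\le(1+B)\kappa^k$.
\end{lemma}

\begin{proof}
For $0\le i\le k$ let $\Psi_i$ be the $L_p$ norm of the random variable
$$
\omega\bigl(m^i\,e_{j_1}\otimes\cdots\otimes e_{j_i}\otimes\e^{i+1}\otimes\cdots\otimes\e^k\otimes e_1^{\otimes(J-k)}\bigr),
$$
where all indices and sign vectors are independent and uniform. Then $\Psi_0\le1$. Fix all factors except the one in position $i+1$. As a function of that factor, the expression is an $\F$-length on $\Z^N$. Applying \eqref{eq:length} and then Minkowski's inequality in the other variables gives $\Psi_{i+1}\le\kappa\Psi_i+B$. Hence $\Psi_k\le(1+B)\kappa^k$.
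\end{proof}

\section{A cotype inequality for arbitrary hosts}

In this section $m=2^\ell\ge2$ is fixed, and $\Lambda=\max\{1,m/\A_m\}$.

\begin{theorem}\label{thm:length}
There are $p\in\mathbb N$ and $B<\infty$, depending only on $\F$ and $m$, such that for all $N\ge pm^p$, every $\F$-length on $\Z^N$ satisfies \eqref{eq:length} with $\kappa=300\,\ell\Lambda$.
\end{theorem}

We deduce this from a statement about a single axis.

\begin{lemma}\label{lem:ramsey}
There are $p\in\mathbb N$ and $B_0>0$, depending only on $\F$ and $m$, with the following property. If $\omega$ is an $\F$-length on $\Z^p$, $\lambda\ge B_0$, and $\omega\le\lambda$ on $\{-1,0,1\}^p$, then $\omega(me_j)\le49\,\ell\Lambda\lambda$ for some $j$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:length}]
Take $p$ and $B_0$ from Lemma~\ref{lem:ramsey}, and put $\Theta=(\E_\e\,\omega(\e)^p)^{1/p}$. Let $I\subseteq\{1,\dots,N\}$ have $p$ elements, and let $\delta\in\{-1,0,1\}^N$ be supported on $I$. Let $\zeta$ be uniform among the vectors in $\{-1,0,1\}^N$ that vanish on $I$. Each of $\delta+\zeta$ and $\zeta$ is distributed as $\e$ conditioned on an event of probability $3^{-p}$. Therefore
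$$
\omega(\delta)\le\|\omega(\delta+\zeta)\|_{L_p}+\|\omega(\zeta)\|_{L_p}\le6\Theta .
$$
Put $\lambda=\max\{6\Theta,B_0\}$. Lemma~\ref{lem:ramsey} applies to the restriction of $\omega$ to $\Z^I$ for every such $I$. So fewer than $p$ indices $j$ have $\omega(me_j)>49\,\ell\Lambda\lambda$. For those indices we use $\omega(me_j)\le m\lambda$. The left side of \eqref{eq:length} is thus at most
$$
49\,\ell\Lambda\lambda+(p/N)^{1/p}m\lambda\le50\,\ell\Lambda\lambda\le300\,\ell\Lambda\Theta+50\,\ell\Lambda B_0 .\qedhere
$$
\end{proof}

\subsection{Proof of Lemma~\ref{lem:ramsey}}
The argument uses the spreading method of Brunel and Sucheston \cite{BS}. For each $t\in\{1,2,4,\dots,m/2\}$ choose a finite metric space $M_t$, with positive distances in $[1,t]$, such that $c_\F(M_t)\ge\A_t/2$. Put
$$
K=\max_t|M_t|,\qquad k=mK^2,\qquad \eta=\Lambda/m\in[1/m,1],\qquad B_0=2K/\eta .
$$
An integer vector $v$ is a sum of $\|v\|_\infty$ vectors with entries in $\{-1,0,1\}$. Hence
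\begin{equation}\label{eq:sup}
\omega(v)\le\lambda\|v\|_\infty .
\end{equation}

For $s\le k$, color each set $\{i_1<\dots<i_s\}\subseteq\{1,\dots,p\}$ by the list of integers
$$
\Bigl\lfloor\frac{\omega(a_1e_{i_1}+\dots+a_se_{i_s})}{\eta\lambda}\Bigr\rfloor,\qquad a\in\{-m,\dots,m\}^s .
$$
By \eqref{eq:sup} the number of colors is bounded in terms of $m$ and $k$. If $p$ is large enough, Ramsey's theorem gives $k$ indices on which all these colorings are constant. Relabel them as $1,\dots,k$, keeping their order. The \emph{pattern} of a vector is the ordered list of its nonzero coordinates. We have arranged that
\begin{equation}\label{eq:spread}
|\omega(v)-\omega(v')|\le\eta\lambda\quad\text{if $v,v'\in\{-m,\dots,m\}^k$ have the same pattern.}
\end{equation}

Fix $l\in\{1,\dots,\ell\}$ and put $t=m2^{-l}$. Split $\{1,\dots,k\}$ into consecutive blocks of length $2^{l-1}$, and let $b_1,b_2,\dots$ be their indicator vectors. There are at least $K^2$ blocks. Put $v_l=t(b_1-b_2)$ and $W=\omega(v_l)$. We claim that
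\begin{equation}\label{eq:W}
W\le48\Lambda\lambda .
\end{equation}

Write $d$ for the metric of $M_t$, and list the pairs of distinct points of $M_t$ as $\{x_i,y_i\}$. Let $\tau_i$ be the power of $2$ with $\tau_i\le d(x_i,y_i)<2\tau_i$; it divides $t$. Define $\psi:M_t\to\Z^k$ by
$$
\psi(z)=\sum_i\min\{\lfloor d(x_i,z)\rfloor,\tau_i\}\,b_{2i-1}.
$$
Consider $w=\psi(y_i)-\psi(x_i)$, and abbreviate $d_i=d(x_i,y_i)\ge1$. Since $\|w\|_\infty\le d_i+1\le2d_i$, we have $\omega(w)\le2d_i\lambda$.

For a lower bound, note that $w$ equals $\tau_i$ on the block $b_{2i-1}$ and vanishes on the block $b_{2i}$. So $w'=w-\tau_i(b_{2i-1}-b_{2i})$ has the same pattern as $w$. By \eqref{eq:spread},
$$
\omega\bigl(\tau_i(b_{2i-1}-b_{2i})\bigr)\le\omega(w)+\omega(w')\le2\omega(w)+\eta\lambda .
$$
Multiplying by $t/\tau_i$ and using \eqref{eq:spread} again gives $W\le(2t/\tau_i)(\omega(w)+\eta\lambda)$. Thus $\omega(w)\ge d_iW/(4t)-\eta\lambda$.

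Now apply property (2) of $\omega$ to the set $\psi(M_t)$. The additive error is at most $2K\le\eta\lambda$. We obtain $Y\in\F$ and $g:M_t\to Y$ with
$$
\frac{d_iW}{4t}-2\eta\lambda\le d_Y(g(x_i),g(y_i))\le3d_i\lambda\qquad\text{for all }i .
$$
If $W<16t\eta\lambda$, then \eqref{eq:W} holds because $t\eta\le\Lambda$. Otherwise the left side is at least $d_iW/(8t)$, so $g$ has distortion at most $24t\lambda/W$. By the choice of $M_t$ and Lemma~\ref{lem:mono}, $W\le48\lambda t/\A_t\le48\lambda m/\A_m$. This proves \eqref{eq:W}.

Finally,
$$
v_l=\frac m{2^{l-1}}\sum_{j\le2^{l-1}}e_j-\frac m{2^l}\sum_{j\le2^l}e_j,
\qquad\text{so}\qquad
me_1=\sum_{l=1}^\ell v_l+\sum_{j\le m}e_j .
$$
Hence $\omega(me_1)\le48\,\ell\Lambda\lambda+\lambda$. \qed

\section{The graphs}

Quotients by random codes were used to produce hard metrics by Khot and Naor \cite{KN}; see also Newman and Rabinovich \cite{NR}. We apply this idea to the tensor lattice. Let $J$ be large, and put
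$$
L=2^J,\qquad Q=3^{J^2},\qquad V=(\Z^J)^{\otimes J},\qquad\Sigma=\Sigma(J,J).
$$
Choose a prime $P\in(2L,4L)$. Let $G=G_J=\Z_P^r$, where $r$ is minimal with $P^r>(3Q)^L$. Then $\log|G|\asymp J^22^J$.

Following Alon and Roichman \cite{AR}, pick $u_1,\dots,u_Q\in G$ independently and uniformly. By Hoeffding's inequality, a given nontrivial character $\chi$ violates
\begin{equation}\label{eq:char}
\Bigl|\frac1Q\sum_{i=1}^Q\operatorname{Re}\chi(u_i)\Bigr|\le\frac12
\end{equation}
with probability at most $2e^{-Q/8}$. For large $J$ this is less than $1/|G|$, so we may fix the $u_i$ so that \eqref{eq:char} holds for all nontrivial $\chi$. By Parseval's identity, every $\phi:G\to\R$ then satisfies
\begin{equation}\label{eq:var}
\operatorname{Var}\phi\le\E_{x,i}|\phi(x+u_i)-\phi(x)|^2 .
\end{equation}

Given a homomorphism $h:V\to G$, let $S$ be the symmetric multiset consisting of the $2Q$ elements $\pm u_i$ and the $Q$ elements $h(\e^1\otimes\cdots\otimes\e^J)$. Note that $0\in S$. Let $d_G$ be the associated word metric.

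\begin{lemma}\label{lem:hash}
There is $h$ such that $d_G(0,h(te))=t$ for every basis tensor $e$ and every integer $0\le t\le L$.
\end{lemma}

\begin{proof}
Since $e\in\Sigma$, the triangle inequality reduces the claim to $d_G(0,h(Le))\ge L$. Choose $h$ uniformly at random. If this fails for $e$, then $h(Le)$ is a sum of $L-1$ elements of $S$. For each of the $(3Q)^{L-1}$ ways to index such a sum, the equation has the form $h(v)=u$. Here $u$ does not depend on $h$, and $v$ is $Le$ minus at most $L-1$ elements of $\Sigma$. The $e$-coordinate of $v$ lies in $[1,2L-1]$, so it is nonzero modulo $P$, and $h(v)$ is uniform in $G$. There are $J^J\le Q$ basis tensors. The probability of failure is thus at most $(3Q)^L/|G|<1$.
\end{proof}

Fix such an $h$. The next lemma is what allows the host to be arbitrary.

\begin{lemma}\label{lem:invariant}
Let $Y\in\F$ and let $f:(G,d_G)\to Y$ be $1$-Lipschitz. Then
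$$
\omega(v)=\E_{x\in G}\,d_Y\bigl(f(x+h(v)),f(x)\bigr)
$$
is an $\F$-length on $V$, and $\omega\le1$ on $\Sigma$.
\end{lemma}

\begin{proof}
Only property (2) needs proof. For $a,b\in A$ put
$$
\phi_{a,b}(x)=d_Y\bigl(f(x+h(a)),f(x+h(b))\bigr).
$$
Its mean is $\omega(a-b)$. Since $G$ is abelian, replacing $x$ by $x+u_i$ moves each of the two points along an edge, and so changes $\phi_{a,b}$ by at most $2$. By \eqref{eq:var}, $\operatorname{Var}\phi_{a,b}\le4$. Hence some $x$ satisfies
$$
\sum_{a,b\in A}|\phi_{a,b}(x)-\omega(a-b)|^2\le4|A|^2 .
$$
Take $g(a)=f(x+h(a))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $m=2^\ell$, and let $p,B,\kappa$ be as in Theorem~\ref{thm:length}. Suppose that $J\ge pm^p$, and put $k=\lfloor J/\ell\rfloor$. Let $f$ be an embedding of $G$ into some $Y\in\F$, rescaled so that its Lipschitz constant is $1$. By Lemmas~\ref{lem:invariant} and~\ref{lem:tensor}, there are a basis tensor $e$ and $x\in G$ with
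$$
d_Y\bigl(f(x+h(m^ke)),f(x)\bigr)\le(1+B)\kappa^k .
$$
By Lemma~\ref{lem:hash} these two points of $G$ are at distance $m^k$. So $c_\F(G_J)\ge(m/\kappa)^k/(1+B)$, and therefore
$$
\liminf_{J\to\infty}\frac{\log c_\F(G_J)}{\log 2^J}\ge\frac{\log\min\{m,\A_m\}-\log(300\,\ell)}{\log m}.
$$
The left side does not depend on $m$. By Lemma~\ref{lem:mono}, the upper limit of the right side as $\ell\to\infty$ is $\beta$. Thus $c_\F(G_J)\ge2^{J(\beta-o(1))}$.

It remains to reduce the degree. By \eqref{eq:char}, the nontrivial normalized eigenvalues of the Cayley graph of $(G,S)$ are at most $2/3$ in absolute value. Let $H_J$ be its replacement product with a bounded degree expander on the index set of $S$. Thus each $x\in G$ is replaced by a copy of that expander, and the vertex $(x,s)$ is also joined to $(x+s,-s)$. The graphs $H_J$ are bounded degree expanders \cite{RVW}, and $\log|H_J|\asymp J^22^J$.

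Each copy of the small expander has diameter $O(J^2)$. So for fixed $s_0$ the map $x\mapsto(x,s_0)$ embeds $G_J$ into $H_J$ with distortion $O(J^2)$. This gives $c_\F(H_J)\ge(\log|H_J|)^{\beta-o(1)}$. The matching upper bound holds because $H_J$ has diameter $O(\log|H_J|)$. The bound on $\D_n$ follows since $\log|H_{J+1}|=O(\log|H_J|)$.
\end{proof}

\section{Applications to coarse embeddings and to Banach spaces}

We use Ne\v set\v ril's theorem \cite{Ne} that finite ordered metric spaces form a Ramsey class. Applied once for each distance, it gives the following. For every finite metric space $M$ and $r\in\mathbb N$ there is a finite metric space $M'$ such that, for any coloring of the pairs of $M'$ with $r$ colors, $M'$ contains an isometric copy of $M$ on which the color of a pair depends only on its distance. The use of Ramsey theory to regularize embeddings goes back to Matou\v sek \cite{Ma92}.

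\begin{lemma}\label{lem:transform}
For each $m\in\mathbb N$ there is $\varphi:\{1,\dots,m\}\to(0,\infty)$ with the following property. Every finite metric space with positive distances in $\{1,\dots,m\}$ admits a map $f$ into some $Y\in\F$ such that
$$
\varphi(d(x,y))\le d_Y(f(x),f(y))\le2\varphi(d(x,y))\qquad(x\ne y).
$$
Moreover $t/(4\A_m)\le\varphi(t)\le t$, and $\varphi(t)\le4(t/s)\varphi(s)$ for $s\le t$.
\end{lemma}

\begin{proof}
Given $M$, take $M'$ as above for $r=\lceil\log_2(2m\A_m)\rceil+2$. Replace its metric $d'$ by $\min\{\lceil d'\rceil,m\}$; this does not affect the copies of $M$. Embed $M'$ into some $Y\in\F$ so that $d/(2\A_m)\le d_Y\le d$, and color each pair by $\lfloor\log_2d_Y\rfloor$. We obtain a function $\varphi$ that works for $M$, with values that are powers of $2$ in $[t/(4\A_m),t]$. At distances that do not occur in $M$, choose any such values.

There are only finitely many such functions. If each of them failed for some space, none would work for the disjoint union of those spaces with cross distances $m$. So one $\varphi$ works for all spaces. The last inequality follows by embedding $\{0,\dots,\lceil t/s\rceil\}$ with the metric $\min\{s|i-j|,t\}$.
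\end{proof}

If $0\le\theta<\theta'<1-\beta$, then for all large $m$ this function satisfies
\begin{equation}\label{eq:growth}
\varphi(1)\le1\qquad\text{and}\qquad\varphi(m)\ge m^{\theta'} .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:compression}]
Let $s$ minimize $\varphi(t)/t^\theta$. By \eqref{eq:growth}, $\varphi(s)\le s^\theta$ and $m^{\theta'}\le4(m/s)s^\theta$. Hence $m/s\to\infty$ as $m\to\infty$. Given $M$, take $m$ so large that the metric $s\lceil d_M\rceil$ is bounded by $m$, and apply Lemma~\ref{lem:transform} to this metric. Since
$$
\varphi(s)u^\theta\le\varphi(su)\le4u\,\varphi(s)\qquad\text{for integers }1\le u\le m/s,
$$
dividing $d_Y$ by $\varphi(s)$ gives \eqref{eq:compression}. Conversely, maps as in \eqref{eq:compression} show that $\A_\Phi=O(\Phi^{1-\theta})$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:coarse} and~\ref{cor:test}]
By Theorem~\ref{thm:compression}, a wide family with $\beta<1$ is coarsely universal. So the first assertion of Corollary~\ref{cor:coarse} follows from Theorem~\ref{thm:main}. For the second, suppose that $\beta(X)<1$, and let $(Z,d)$ be locally finite. Applying Theorem~\ref{thm:compression} to $\max\{d,1\}$ shows that the finite subsets of $Z$ embed coarsely into $X$ with common moduli. By Ostrovskii's theorem \cite{Os}, this implies that $Z$ embeds coarsely into $X$. The upper bound on $\D_n(X)$ is Bourgain's.

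Under the hypothesis of Corollary~\ref{cor:test}, the family is wide and $\beta=0$. Letting $\theta\to1$ in \eqref{eq:compression} gives $c_\F(M)\le16$ for all $M$. So $\F$ is universal by \cite[Theorem 1.6]{MN}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:banach}]
Suppose that $C_q(X)<\infty$ and $0<\theta<1-\beta(X)$. It suffices to show that $\theta\le1-2/q$.

Let $T$ maximize $\varphi(t)/t^\theta$. By \eqref{eq:growth}, $T^{1-\theta}\ge\varphi(T)/T^\theta\ge m^{\theta'-\theta}$, so $T$ can be made arbitrarily large. Put $N=\lfloor(T/\log T)^2\rfloor$, and apply Lemma~\ref{lem:transform} to $\Z_{2T}^N$ with its $\ell_\infty$ metric. Multiply the resulting map by $T^\theta/\varphi(T)$, and extend it periodically to $\R^N$ by rounding the coordinates down. We obtain a bounded periodic map $f:\R^N\to X$ with
$$
\|f(x)-f(y)\|\le2(\|x-y\|_\infty+1)^\theta,\qquad\|f(x+Te_j)-f(x)\|\ge T^\theta .
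$$

We smooth $f$ in the manner of Bourgain \cite{B87}. Let $g$ be a standard Gaussian vector in $\R^N$, and put $F(x)=\E f(x+\sqrt Ng)$. Then $\|F(x)-f(x)\|\le C(N\log N)^{\theta/2}$. For $\sigma\in\{-1,1\}^N$ write $g=\xi\sigma/\sqrt N+g'$, where $\xi$ is a standard normal variable independent of $g'$. Gaussian integration by parts gives
$$
\sum_{j=1}^N\sigma_j\partial_jF(x)=\E\Bigl[\xi\bigl(f(x+\sqrt Ng'+\xi\sigma)-f(x+\sqrt Ng')\bigr)\Bigr].
$$
The right side has norm at most $2\,\E|\xi|(|\xi|+1)\le4$. Hence $\sum_j\|\partial_jF(x)\|^q\le(4C_q(X))^q$ for all $x$. Averaging over a period and using Jensen's inequality, we find $j$ and $x$ with
$$
\|F(x+Te_j)-F(x)\|\le4C_q(X)TN^{-1/q}.
$$
Consequently
$$
T^\theta\le4C_q(X)TN^{-1/q}+C(N\log N)^{\theta/2}.
$$
The last term is $o(T^\theta)$, and the one before it is $T^{1-2/q+o(1)}$. So $\theta\le1-2/q$. The bounds on $\D_n(X)$ now follow from Theorem~\ref{thm:main} and Bourgain's theorem.

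For sharpness, put $\theta=1-2/q$ and let $X$ be the Lipschitz-free space over $c_0$ with the metric $\|x-y\|_\infty^\theta$. By \cite[Proposition 2.1]{CL}, $X$ has cotype $q'$ for all $q'>2/(1-\theta)=q$. It contains the $\theta$-snowflake of every finite metric space isometrically, so $\A_\Phi(X)\le\Phi^{2/q}$. Thus $2/q\ge\beta(X)\ge2/q_X\ge2/q$.
\end{proof}

\section{The Maurey--Pisier theorem for metric cotype}

We prove Theorem~\ref{thm:MP}. The main step is a discrete form of Kirchheim's metric differentiation \cite{Ki}, in the spirit of coarse differentiation \cite{EFW}.

\subsection{Metric cotype bounds Rademacher cotype}
This is a real version of \cite[Section 5.1]{MN}. If $E$ is finitely representable in $\M$, then each instance of \eqref{eq:cotype} passes from $\M$ to $E$. Given $v_1,\dots,v_n\in E$, apply it to $f(x)=\sum_j|x_j|v_j$, where $|\cdot|$ is the distance to $0$ in $\Z_m$.

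The average of $\bigl||x_j+m/2|-|x_j|\bigr|$ is at least $m/4$. So the left side of \eqref{eq:cotype} is at least $(m/4)^q\sum_j\|v_j\|^q$. The increments $|x_j+\e_j|-|x_j|$ are independent, symmetric and bounded by $1$. By the contraction principle, the expectation on the right is at most $\E\|\sum_j\pm v_j\|^q$. Hence $C_q(E)\le4\Gamma_q(\M)$.

\subsection{Extracting a norm}
Let $0<\Gamma<\Gamma_q(\M)$. There is $n$ such that for every even $m$ some $f:\Z_m^n\to\M$ violates \eqref{eq:cotype}. Rescale the metric so that $\E_{x,\e}\,d(f(x+\e),f(x))^q=1$. We take $m$ to be a large power of $2$. For $v\in\Z^n$ and $t$ a power of $2$, put
$$
\phi_{v,t}(x)=\frac{d(f(x+tv),f(x))}t,\qquad a_v(t)=\|\phi_{v,t}\|_{L_q}.
$$
By the triangle inequality, $a_v(t)$ is nonincreasing in $t$, and $a_v(1)\le3^{n/q}\|v\|_\infty$.

Fix $K\in\mathbb N$ and write $I_K=\{-K,\dots,K\}^n$. Let $R\ge2$ be a power of $2$, and let $\delta>0$. If $m$ is large enough, the pigeonhole principle gives $t$ with $Rt\le m/2$ and $a_v(t)-a_v(Rt)\le\delta$ for all $v\in I_{2K}$. For $R'\in\{2,R\}$ we have
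$$
0\le\phi_{v,R't}(x)\le\bar\phi(x):=\frac1{R'}\sum_{i=0}^{R'-1}\phi_{v,t}(x+itv).
$$
Each translate in this sum has norm $a_v(t)$, and $\|\phi_{v,R't}\|_{L_q}\ge a_v(t)-\delta$. By the uniform convexity of $L_q$, the translates are close to each other. Also
$$
\|\bar\phi-\phi_{v,R't}\|_{L_q}^q\le\|\bar\phi\|_{L_q}^q-\|\phi_{v,R't}\|_{L_q}^q .
$$
It follows that $\|\phi_{v,t}-\phi_{v,R't}\|_{L_q}\to0$ as $\delta\to0$, uniformly in $f$, when $n,K,R$ are fixed. Moreover, for $b\in I_K$,
$$
|\phi_{v,Rt}(x+tb)-\phi_{v,Rt}(x)|\le\frac{\phi_{b,t}(x)+\phi_{b,t}(x+Rtv)}R ,
$$
and the right side has $L_q$ norm at most $2\cdot3^{n/q}K/R$. So by choosing $R$ large and then $\delta$ small, we can make the mean of
$$
\Delta(x)=\sum_{a,b\in I_K}|\phi_{a-b,t}(x+tb)-\phi_{a-b,t}(x)|^q+\sum_{v\in I_K}|\phi_{2v,t}(x)-2\phi_{v,t}(x)|^q
$$
as small as we wish. For the second sum we used $\phi_{2v,t}=2\phi_{v,2t}$.

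Put $U(x)=\sum_j\phi_{e_j,t}(x)^q$ and $W(x)=\E_\e\,\phi_{\e,t}(x)^q$. Since $f$ violates \eqref{eq:cotype}, we have $\E U\ge\sum_ja_{e_j}(m/2)^q>(2\Gamma)^q$, while $\E W\le1$. If $\E\Delta$ is small enough, there is therefore a point $x$ with
$$
U(x)>(3\Gamma/2)^qW(x)+K\Delta(x).
$$
For this $x$ define
$$
\nu_K(v)=\frac{\phi_{v,t}(x)}{U(x)^{1/q}},\qquad\rho_K(a,b)=\frac{d(f(x+ta),f(x+tb))}{t\,U(x)^{1/q}} .
$$
Then $\sum_j\nu_K(e_j)^q=1$. On $I_K$, both $|\rho_K(a,b)-\nu_K(a-b)|$ and $|\nu_K(2v)-2\nu_K(v)|$ are at most $K^{-1/q}$. In particular $\rho_K(a,b)\le2\|a-b\|_1$ there.

Along a subsequence $K\to\infty$, the functions $\nu_K$ converge pointwise to a symmetric subadditive function $\nu$ on $\Z^n$ with $\nu(2v)=2\nu(v)$. Such a function is the restriction of a seminorm on $\R^n$. Let $E$ be the normed space $\R^n/\ker\nu$. Since $\rho_K(a,b)\to\nu(a-b)$, and rational points are dense, $E$ is finitely representable in $\M$. By Jensen's inequality,
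$$
\sum_{j=1}^n\nu(e_j)^q=1\ge(3\Gamma/2)^q\,\E_\e\,\nu(\e)^q\ge\Gamma^q\,\E\,\nu\Bigl(\sum_{j=1}^n\pm e_j\Bigr)^q .
$$
Hence $C_q(E)\ge\Gamma$. This proves that $\Gamma_q(\M)\le C_q^*(\M)$.

\subsection{Passing to a single Banach space}
Assume that $q=q_\M>2$. For a nonzero normed space $E$, let $\psi_E(k)$ be the least constant such that
$$
\sum_{j=1}^k\|v_j\|^2\le\psi_E(k)^2\,\E\Bigl\|\sum_{j=1}^k\pm v_j\Bigr\|^2\qquad(v_1,\dots,v_k\in E).
$$
This sequence is nondecreasing and submultiplicative \cite[Chapter 13]{MS}.

Fix $2<r<q$ and $n\ge2$. We claim that some finite dimensional $E$ that is finitely representable in $\M$ satisfies $\psi_E(k)\ge k^{1/2-1/r}$ for all $k\le n$. Otherwise submultiplicativity gives $\psi_E(k)\le\sqrt n\,k^{1/2-1/r}$ for all such $E$ and all $k$. If $\|v_1\|\ge\|v_2\|\ge\cdots$, applying this to the first $k$ vectors yields
$$
\|v_k\|\le\sqrt n\,k^{-1/r}\Bigl(\E\Bigl\|\sum_j\pm v_j\Bigr\|^2\Bigr)^{1/2}.
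$$
So $C_{r'}^*(\M)<\infty$, and hence $\Gamma_{r'}(\M)<\infty$, for $r<r'<q$. This contradicts the definition of $q$.

Choose such spaces $E_n$ for a sequence $r_n\uparrow q$, and let $Z$ be their ultraproduct along a free ultrafilter. Then $Z$ is finitely representable in $\M$, so $q_Z\le q$. Also $\psi_Z(k)\ge k^{1/2-1/q}$ for all $k$, so $Z$ is infinite dimensional and $q_Z\ge q$. By the Maurey--Pisier theorem \cite{MP}, $Z$ contains every $\ell_q^n$ almost isometrically. This completes the proof of Theorem~\ref{thm:MP}. \qed

\section{Discussion and open problems}\label{sec:open}

1. The dichotomy problem remains open. By Theorems~\ref{thm:main} and~\ref{thm:compression}, a host with $\D_n(\F)=O((\log n)^\alpha)$ for some $\alpha<1$ must contain all finite metric spaces with every compression exponent below $1-\alpha$. The spaces of \cite{CL} are natural candidates. For such hosts, no space of aspect ratio $O(\log n)$ can improve on the exponent in Theorem~\ref{thm:main}. A better lower bound would have to use spaces with many more scales.

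2. The $o(1)$ in Theorem~\ref{thm:main} depends on the host, through the sizes of the spaces $M_t$ in Lemma~\ref{lem:ramsey}. Is $\D_n(\F)=\Omega(\log n)$ whenever $\F$ is not coarsely universal? Does this hold for every Banach space of cotype $2$?

3. Our proof finds one distant pair that is contracted. It does not give a Poincar\'e inequality for a random pair of vertices. Nor does it exclude coarse embeddings of $\{H_J\}$ whose compression grows more slowly than every power. We do not know whether a host that is not coarsely universal must fail to contain coarsely some sequence of bounded degree graphs. For spaces of nonpositive curvature this is asked in \cite{EMN}.

\end{document}
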